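\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

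\title{The homology of asymptotic mapping class groups\\ in finite and infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the integral homology, in all degrees, of the asymptotic mapping class group of every surface obtained from a compact oriented surface $O$ by attaching pieces of genus $h$ along trees of arity $d$. For $h\geq 1$ it is the homology of an explicit infinite loop space. It agrees with the stable homology of the mapping class groups exactly when $d$ is even and $d-1$ is prime to $h$. For $h=0$ it is the $\Diff(O)$-equivariant homology of a space of sections over $O$, which is contractible when $d=2$. In particular, the universal mapping class group of genus zero has the homology of $B{\rm SO}(3)$, and its analogue in genus $g\geq 2$ has the homology of the mapping class group of the closed surface of genus $g$. The same method shows that the braided Thompson group is acyclic.

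\vspace{0.2cm}
\noindent 2020 MSC Classification: 57K20, 20J06, 20F65, 55P47, 55R80.

\noindent Keywords: asymptotic mapping class group, Thompson group, stable homology, cobordism category, scanning.
\end{abstract}

\section{Introduction}
\subsection{Statements of the main results}

Funar and Kapoudjian \cite{FK09} constructed a finitely generated group $\M$ of mapping classes of a surface of infinite genus, and proved that its rational homology is the stable rational homology of the mapping class groups. This group has analogues in finite genus: the universal mapping class group $\B_0$ of genus zero \cite{FK04} and the groups $\B_g$ of Aramayona and Funar \cite{AF}.

Aramayona, Bux, Flechsig, Petrosyan and Wu \cite{ABFPW} placed all of them in one family, which we write $\B_{d,r}(O,h)$. Here $O$ is a compact connected oriented surface, to which pieces of genus $h\geq 0$ are attached along $r\geq 1$ infinite trees of arity $d\geq 2$ (Definition \ref{group}). Thus $\M=\B_{2,1}(S^2,1)$ and $\B_g=\B_{2,1}(\Sigma_g,0)$, where $\Sigma_g$ is closed of genus $g$. Each of these groups is an extension of the Higman--Thompson group $V_{d,r}$ by a direct limit $P\M$ of pure mapping class groups. They are of type $F_\infty$ for $h\leq 1$ \cite{ABFPW}.

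\vspace{0.2cm}\noindent
Szymik and Wahl \cite{SzW} showed that $V=V_{2,1}$ is acyclic. With this input, the argument of \cite{FK09} identifies the integral homology of $\B_{2,r}(O,1)$ with the stable homology \cite{ABFPW}, and does the same for $\B_g$ in degrees at most $2g/3$ \cite{AF}. That argument does not reach $d>2$, where $V_{d,r}$ is not acyclic. Nor does it reach the unstable degrees in finite genus, where the homology of $P\M$ need not be finitely generated. When $O$ is a disc and $h=0$, Skipper and Wu \cite{SkW} proved homological stability in $r$. They left open the computation of the homology, and the question whether the braided Thompson group is acyclic.

We treat all values of $d,r,O,h$ and all degrees. A map is called {\em acyclic} if all its homotopy fibres have the integral homology of a point. Equivalently, it induces an isomorphism in homology for every local system on its target. Between connected spaces, such a map identifies the target with a plus construction of the source.

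\vspace{0.2cm}\noindent
Let $\MT=MT{\rm SO}(2)$ be the Madsen--Tillmann spectrum, so that $\Omega^\infty_0\MT$ carries the stable homology of the mapping class groups \cite{MW}. Let $\Sph$ be the sphere spectrum, and let $\tau:\Sph\to\MT$ be the class of $S^2$, which generates $\pi_0\MT\cong\Z$. We write $\Sph/k$ and $\MT/k\tau$ for the cofibres of $k$ and of $k\tau$. In infinite genus we prove:

\begin{theorem}\label{infinite}
Let $h\geq 1$ and $k=\gcd(h,d-1)$. For all $O$ and $r$ there is an acyclic map
\[
B\B_{d,r}(O,h)\longrightarrow
\begin{cases}
\Omega^\infty_0(\MT\vee \Sph/k) & \text{if $(d-1)/k$ is odd,}\\
\Omega^\infty_0\big((\MT/k\tau)\vee \Sph\big) & \text{if $(d-1)/k$ is even.}
\end{cases}
\]
\end{theorem}

\noindent For $\M$ itself this recovers the result of \cite{ABFPW}. In general it gives the exact range in which the theorem of Funar and Kapoudjian holds integrally:

\begin{corollary}\label{stable}
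Let $h\geq1$. The groups $H_*(\B_{d,r}(O,h),\Z)$ are isomorphic to the stable homology groups of the mapping class groups if and only if $d$ is even and $\gcd(h,d-1)=1$.
\end{corollary}

\noindent In finite genus the answer depends on $O$. Let $\Diff(O)$ be the topological group of orientation-preserving diffeomorphisms which are the identity near $\partial O$. Let $\Fr_x\simeq {\rm SO}(2)$ be the space of positive frames at $x\in O$ modulo positive scalars, and let $Z_d=S^2\cup_{d-1}D^3$ be the Moore space. Denote by $\Gamma(O)$ the space of compactly supported sections, over the interior of $O$, of the bundle with fibres $(\Fr_x)_+\wedge Z_d$. Homotopy quotients are denoted by $\hq$.

\begin{theorem}\label{finite}
The components $\Gamma_r(O)$ of $\Gamma(O)$ are indexed by $r$ modulo $d-1$. For all $O$, $d$ and $r$ there is an acyclic map
\[ B\B_{d,r}(O,0)\longrightarrow \Gamma_r(O)\hq \Diff(O). \]
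\end{theorem}

\begin{corollary}\label{binary}
The map $B\B_{d,r}(O,0)\to B\Diff(O)$ induces an isomorphism in homology with coefficients in $\Z[\frac1{d-1}]$, and is acyclic if $d=2$. In particular:
\begin{enumerate}
\item $H_*(\B_0,\Z)\cong H_*(B{\rm SO}(3),\Z)$.
\item For $g\geq 2$, the projection of $\B_g$ onto the mapping class group of $\Sigma_g$ has acyclic kernel. It induces an isomorphism in homology in every degree.
\end{enumerate}
\end{corollary}

\noindent For the disc $D$, the group $\B_{d,r}(D,0)$ is the oriented ribbon Higman--Thompson group $RV^+_{d,r}$ \cite{SkW}. It contains the braided Higman--Thompson group $bV_{d,r}$ \cite{AC}, and $bV=bV_{2,1}$ is the braided Thompson group of Brin and Dehornoy \cite{Br,De}.

\begin{theorem}\label{braided}
There are acyclic maps
\[ B(bV_{d,r})\to\Omega^2_0 Z_d,\qquad B(RV^+_{d,r})\to\Omega^2_0\big({\rm SO}(2)_+\wedge Z_d\big). \]
In particular $bV$ and $RV^+_{2,1}$ are acyclic.
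\end{theorem}

\noindent Theorem \ref{infinite} is obtained by mapping a category of forests to the cobordism category, and it rests on \cite{SzW} and \cite{GMTW}. The other two theorems use a scanning map in the manner of Segal and McDuff \cite{Se,Mc}. Delarue \cite{Del} has used scanning to recover the stable homology of the groups $V_{d,r}$. The main point here is that our scanning map is acyclic without any stabilization. We prove this with a splitting construction of the kind used in \cite{GKRW}, together with the fact that subdividing all the discs of a configuration is homotopic to the identity. The acyclicity of $RV^+_{2,1}$ parallels that of the full mapping class group of a disc minus a Cantor set, due to Palmer and Wu \cite{PW}. We do not treat the half-twist groups of \cite{AF}, or the manifolds of higher dimension of \cite{ABFPW}.

\subsection{Definitions}
\subsubsection{The groups $\B_{d,r}(O,h)$}

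Fix a compact connected oriented surface $P$ of genus $h$ with $d+1$ parametrized boundary circles: one input and $d$ numbered outputs. Let $O_r$ be obtained by removing $r$ open discs from the interior of $O$ and parametrizing the new circles. Glue a copy of $P$ by its input to each new circle, then a copy to each output, and so on. The resulting surface is denoted by $\mathcal S$, and the copies of $P$ are its {\em pieces}.

\begin{definition}\label{group}
A connected union $\Sigma$ of $O_r$ and finitely many pieces is {\em admissible}. Its boundary circles outside $\partial O$ are {\em free}. An orientation-preserving diffeomorphism $f$ of $\mathcal S$, equal to the identity near $\partial O$, is {\em asymptotically rigid} if there is an admissible $\Sigma$ such that $f(\Sigma)$ is admissible and $f$ maps each piece outside $\Sigma$ to a piece by the identity of $P$. The isotopy classes of these diffeomorphisms form the group $\B_{d,r}(O,h)$.
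\end{definition}

\noindent In \cite{ABFPW} this group is written $\B_{d,r}(O,\Sigma_h)$.

\subsubsection{Forests and the Higman--Thompson groups}

A {\em tree} will be a finite rooted subtree of the infinite planar $d$-ary tree in which every vertex has $0$ or $d$ children. A vertex with its $d$ children is a {\em caret}. Admissible subsurfaces correspond to forests of $r$ trees. An element of $V_{d,r}$ is given by two such forests and a bijection between their leaves, up to adding carets at corresponding leaves. By \cite{ABFPW} there is an exact sequence
\begin{equation}\label{ses}
1\to P\M\to \B_{d,r}(O,h)\to V_{d,r}\to 1,
\end{equation}
where $P\M$ is the direct limit of the groups $\pi_0\Diff(\Sigma)$ over the admissible subsurfaces. Hence an element of $\B_{d,r}(O,h)$ is the same as a mapping class $\Sigma\to\Sigma'$ between admissible subsurfaces which respects the boundary parametrizations, up to enlarging $\Sigma$ and extending rigidly. Likewise, an element of $bV_{d,r}$ is given by two forests and a braid joining their leaves, up to adding carets and replacing the corresponding strand by $d$ parallel ones.

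We shall use that the components of $\Diff(\Sigma)$ are contractible unless $\Sigma$ is a sphere or a torus, and that $\Diff(S^2)\simeq{\rm SO}(3)$ \cite{Sm,EE,ES}. Spaces are compactly generated.

\section{Classifying spaces}

Let $\F$ be the category whose objects are finite sets, and in which a morphism $I\to J$ is a forest with roots $I$ together with a bijection from its leaves to $J$. Composition is grafting. Disjoint union makes $\F$ symmetric monoidal. Let $\F^+$ be the full subcategory of nonempty sets. The components of its classifying space $|\F^+|$ are indexed by the cardinality modulo $d-1$. The category $I/\F$ is equivalent to the poset of forests with roots $I$, which is directed.

Let $\G$ be a pseudofunctor from $\F^+$ to groupoids and $\C$ its Grothendieck construction, so that $|\C|\simeq\hocolim_{\F^+}B\G$ by \cite{Tho}. For an object $c$ over $I$ and a forest $F$ with roots $I$, let $c_F$ be the image of $c$ under $F$. The next lemma is a standard way to model Thompson-like groups; compare \cite{Thu,SzW}.

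\begin{lemma}\label{ore}
\begin{enumerate}
\item The functor $\C\to\C[\C^{-1}]$ induces an equivalence of classifying spaces. The group $\pi_1(|\C|,c)$ consists of the triples $(F,F',f)$, where $f:c_F\to c_{F'}$ is an isomorphism in $\C$, up to enlarging $F$ and $F'$ simultaneously along $f$.
\item For a functor $\mathcal X$ from $\F^+$ to spaces, the homotopy fibre of $\hocolim\mathcal X\to|\F^+|$ at $I$ is $\hocolim_{I/\F}\mathcal X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $c/\C$ is equivalent to $I/\F$, hence to a directed poset. So $\C$ has a calculus of fractions, and
\[ \C[\C^{-1}](c',c)=\varinjlim_F\C(c',c_F).\]
This gives the description of the automorphisms of $c$. It also shows that the comma category of $\C\to\C[\C^{-1}]$ over $c$ is the directed colimit of the categories $\C/c_F$. These have terminal objects, so Quillen's Theorem A proves (1).

For $\C=\F^+$, this comma category is the universal cover of the component of $I$. It is the directed colimit of the categories $\F^+/J$ over $I\to J$, and the homotopy colimit of $\mathcal X$ over $\F^+/J$ is $\mathcal X(J)$. This proves (2).
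\end{proof}

\noindent When $\G$ is trivial, we find that the component $\F_r$ of $\F^+$ containing $\{1,\dots,r\}$ has $|\F_r|\simeq BV_{d,r}$.

From now on, $\G(I)$ is the groupoid of compact connected oriented surfaces with boundary $\partial O\sqcup (I\times S^1)$, and of isotopy classes of diffeomorphisms relative to the boundary. A forest acts by gluing one copy of $P$ for each caret. By Lemma \ref{ore}, the component of $O_r$ in $|\C|$ is $B\B_{d,r}(O,h)$, and its projection to $|\F_r|$ realizes (\ref{ses}).

\section{The proof of theorem \ref{infinite}}

\subsection{The map to an infinite loop space}

Let $\Cob$ be the symmetric monoidal $\infty$-category of closed oriented $1$-manifolds and oriented cobordisms. Its morphism spaces are disjoint unions of spaces $B\Diff(\Sigma)$. Write $\MT[1]$ for the suspension of $\MT$, and put $q=d-1$. We use three known results.

\begin{enumerate}
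\item[(a)] There is an equivalence of infinite loop spaces $|\Cob|\simeq\Omega^\infty\MT[1]$ \cite{GMTW,Ng}. One has $\pi_{-1}\MT=\pi_1\MT=0$. There is a map $t:\MT\to\Sph$ which induces the Euler characteristic on $\pi_0$ \cite[\S3]{GMTW}, so that $t\tau=2$.
\item[(b)] Let $\Sigma$ be a connected cobordism of genus $g$ from $A$ to $A'$. The canonical map from $B\Diff(\Sigma)$ to the component of $\Sigma$ in the space of paths from $A$ to $A'$ in $|\Cob|$ is a homology isomorphism in a range of degrees which depends only on $g$ and tends to infinity with it. This is Harer stability \cite{Ha} together with the Madsen--Weiss theorem \cite{MW}, in the form of \cite[\S7]{GMTW}.
\item[(c)] Let $K$ be the connective spectrum associated with the symmetric monoidal category $\F$. Then $K\simeq\Sph/q$, and the group completion map from $|\F_r|$ to its component of $\Omega^\infty K$ is acyclic. Szymik and Wahl \cite{SzW} prove this for the groupoid of free Cantor algebras, which is $\F[\F^{-1}]$. Lemma \ref{ore} transfers it to $\F$.
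\end{enumerate}

\noindent Sending $I$ to $I\times S^1$ and gluing copies of $P$ along a forest defines a symmetric monoidal functor $\Phi:\F\to\Cob$. It induces a map of spectra $\varphi:K\to\MT[1]$. Let $E$ be the fibre of $\varphi$.

\begin{proposition}\label{toE}
For $h\geq1$ there is an acyclic map $B\B_{d,r}(O,h)\to\Omega_0^\infty E$.
\end{proposition}

\begin{proof}
Let $\mathcal P(I)$ be the space of paths from $\partial O$ to $\Phi(I)$ in $|\Cob|$. The space $B\G(I)$ is a union of components of $\Cob(\partial O,\Phi(I))$, so there is a map $B\G(I)\to\mathcal P(I)$, natural in $I\in\F^+$.

The functor $\mathcal P$ takes all morphisms to equivalences. Therefore $Q=\hocolim_{\F_r}\mathcal P$ is the homotopy fibre of $|\F_r|\to|\Cob|$. In other words, $Q$ is the pull-back of $\Omega^\infty E\to\Omega^\infty K$ along $|\F_r|\to\Omega^\infty K$. Let $Q_0$ be the component which receives $B\B_{d,r}(O,h)$. By (c), $Q_0$ maps acyclically to a component of $\Omega^\infty E$.

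It remains to study the map $B\B_{d,r}(O,h)\to Q_0$ over $|\F_r|$. The homomorphism $\pi_1K\to\pi_0\MT=\Z$ vanishes, because $\pi_1K$ is finite. So the fibre of $Q_0\to|\F_r|$ is connected, and is equivalent to $\Omega^\infty_0\MT$. By Lemma \ref{ore}(2), the induced map of fibres $BP\M\to\Omega_0^\infty\MT$ is the homotopy colimit of the maps in (b) over the admissible subsurfaces. Their genus tends to infinity, since $h\geq1$. This map is thus a homology isomorphism. Its target is simply connected, so it is acyclic. Hence $B\B_{d,r}(O,h)\to Q_0$ is acyclic.
\end{proof}

\subsection{The spectrum $E$}

For integers $a,b$, let $E(a,b)$ be the cofibre of $(a\tau,b):\Sph\to\MT\vee\Sph$. Changing the sign of $a$ or of $b$ does not change its homotopy type.

\begin{lemma}\label{Ehq}
$E\simeq E(h,q)$.
\end{lemma}

\begin{proof}
The spectrum $\Sph/q$ is the homotopy coequalizer of $1$ and $d$ on $\Sph$. A map from it to a spectrum $Y$ is thus given by a point $y\in\Omega^\infty Y$ and a path from $y$ to $d\cdot y$. The one-point set and the caret define in this way a map $j:\Sph/q\to K$, which is an isomorphism on $\pi_0$. By (c), the homology of both spectra is concentrated in degree zero. So $j$ is an equivalence.

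The composite $\varphi j$ is given by the point $S^1$ and the path $P$. The disc is a path from $\emptyset$ to $S^1$. Consequently $\varphi j$ factors as
\[ \Sph/q\longrightarrow\Sph[1]\longrightarrow\MT[1],\]
where the first map collapses the bottom cell. Up to sign, the second map is the loop in $|\Cob|$ which runs through one disc, then through $P$, and then backwards through $d$ discs.

The Euler characteristic is additive under composition of cobordisms, and takes on this loop the value
\[ 1+(1-2h-d)-d=-2(h+q).\]
The loop therefore represents $-(h+q)\tau$. The fibre of $\varphi j$ is the homotopy push-out of $q:\Sph\to\Sph$ along this element, namely $E(h+q,q)$. Finally, the automorphism $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ of $\MT\vee\Sph$ shows that $E(h+q,q)\simeq E(h,q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
The automorphisms $\left(\begin{smallmatrix}1&\pm\tau\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\ \pm t&1\end{smallmatrix}\right)$ of $\MT\vee\Sph$ give
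\[ E(a,b)\simeq E(a\pm b,b)\simeq E(a,b\pm2a).\]
Suppose that $ab\neq0$. A move of the first kind decreases $|a|+|b|$ if $|b|<2|a|$, and a move of the second kind does so otherwise. Both kinds preserve $k=\gcd(a,b)$ and the parity of $b/k$. Starting from $(h,q)$ we therefore reach $(0,\pm k)$ if $q/k$ is odd, and $(\pm k,0)$ if $q/k$ is even. Since
\[E(0,k)=\MT\vee\Sph/k\quad\text{and}\quad E(k,0)=(\MT/k\tau)\vee\Sph,\]
the theorem follows from Proposition \ref{toE} and Lemma \ref{Ehq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
If $d$ is odd, then $H_1(V_{d,r},\Z)=\Z/2$ \cite{SzW}. So $\B_{d,r}(O,h)$ is not perfect, whereas the stable $H_1$ vanishes.

If $d$ is even, then $(d-1)/k$ is odd, and we obtain the homology of $\Omega_0^\infty\MT\times\Omega_0^\infty\Sph/k$. For $k=1$ the second factor is contractible. For $k>1$ it is not acyclic \cite{SzW}. Both factors have finite type, so by the K\"unneth formula some mod $p$ Betti number of the product exceeds that of $\Omega_0^\infty\MT$.
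\end{proof}

\begin{remark}
For $d>2$ the isomorphism of Corollary \ref{stable} is never induced by the inclusion of $P\M$. Otherwise $\Omega_0^\infty\MT\to\Omega_0^\infty E$ would be a homology isomorphism of connected $H$-spaces, hence an equivalence, and $\Omega^\infty_0\Sph/q$ would be contractible.
\end{remark}

\section{The scanning map}

\subsection{Subdividing discs}

From now on $h=0$. Let $D$ be the closed unit disc. Choose maps $\phi_j(z)=a_j+\rho z$, with real $a_1<\dots<a_d$ and $\rho>0$, which send $D$ to disjoint discs in its interior. We take for $P$ the complement in $D$ of the interiors of these discs. For a vertex $v=j_1\cdots j_n$ of the infinite tree, put $\phi_v=\phi_{j_1}\circ\cdots\circ\phi_{j_n}$.

Let $M$ be an oriented surface without boundary. A {\em disc} in $M$ is an orientation-preserving smooth embedding $e:D\to M$. A {\em configuration} is a finite set of discs with disjoint images. We write $c\leq c'$ if $c'$ is obtained by replacing each $e\in c$ with the discs $e\phi_v$, where $v$ runs over the leaves of some tree $T_e$.

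Let $\T_p$ be the discrete set of chains of trees $T_1\subseteq\dots\subseteq T_p$; thus $\T_0$ is a point. A chain $c_0\leq\dots\leq c_p$ amounts to the configuration $c_0$ with a label in $\T_p$ on each disc. These chains form a simplicial space
\[ X_p(M)=\coprod_{n\geq0}\Emb(\{1,\dots,n\}\times D,M)\times_{S_n}\T_p^{\,n},\]
the nerve of the topological poset of configurations. Its degeneracies are inclusions of unions of components, so it is a good simplicial space. Let $X(M)$ be its realization, and $X^+(M)$ the part formed by nonempty configurations. If $M$ is connected, the number of discs identifies $\pi_0X^+(M)$ with $\Z/(d-1)$.

A disc in $\R^2$ is {\em straight} if it is a translation composed with a positive homothety. Using only straight discs, we obtain a subspace $X^+_{\rm st}(\R^2)\subset X^+(\R^2)$.

\begin{lemma}\label{model}
The component indexed by $r$ of $X^+({\rm int}\,O)\hq\Diff(O)$ is $B\B_{d,r}(O,0)$. That of $X^+_{\rm st}(\R^2)$ is $B(bV_{d,r})$.
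\end{lemma}

\begin{proof}
Subdivision makes $I\mapsto\Emb(I\times D,M)$ a functor on $\F^+$. Its homotopy colimit is the classifying space of a topological category. The objects are the nonempty configurations with an indexing of their discs, and there is a morphism, necessarily unique, exactly when the underlying configurations satisfy $c\leq c'$. Forgetting the indexing is fully faithful, and on objects it is a surjective covering map. It thus induces a weak equivalence, natural in $M$,
\[ \hocolim_{I\in\F^+}\Emb(I\times D,M)\simeq X^+(M).\]

By isotopy extension, $\Emb(I\times D,{\rm int}\,O)\hq\Diff(O)\simeq B\Diff(\Sigma)$, where $\Sigma$ is the complement of the open discs. This space is aspherical, since $\Sigma$ has boundary. Its fundamental groupoid is the component of $\G(I)$ formed by the surfaces having the genus of $O$, and subdivision corresponds to gluing copies of $P$. This proves the first assertion, by the description of $|\C|$ in Section 2.

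The space of straight embeddings of $I\times D$ is equivalent to the space of injections $I\to\R^2$, which is aspherical. On fundamental groupoids, subdivision replaces a strand of a braid by parallel strands. The second assertion now follows from Lemma \ref{ore}(1).
\end{proof}

\subsection{The target}

Define a simplicial pointed space by $Z_p=(D/\partial D)\wedge(\T_p)_+$. Let $T_0$ denote the trivial tree. The degeneracy $s_i$ repeats $T_i$, and for $i\geq1$ the face $\partial_i$ omits $T_i$. If $v$ is a leaf of $T_1$, set
\[ \partial_0\big(\phi_v(z);T_1,\dots,T_p\big)=\big(z;T_2|_v,\dots,T_p|_v\big),\]
where $T|_v$ is the tree formed by $v$ and its descendants in $T$. Points outside these discs $\phi_v(D)$ go to the base point. Put $Z=|Z_\bullet|$. In this section and the next, $Z_p$ always denotes a level of this simplicial space, and $Z_d$ the Moore space of the introduction.

\begin{lemma}\label{moore}
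$Z$ is homotopy equivalent to the Moore space $S^2\cup_{d-1}D^3$.
\end{lemma}

\begin{proof}
Each level is a wedge of $2$-spheres. So $Z$ is simply connected, and $\widetilde H_{*+2}(Z)$ is the homology of the normalized complex with basis, in degree $p$, the strict chains $T_0\subsetneq T_1\subsetneq\dots\subsetneq T_p$.

Filter this complex by the number of carets of $T_p$. Both $\partial_0$ and $\partial_p$ lower the filtration. The summand of the associated graded complex indexed by a nontrivial tree $T$ is therefore a shift of the augmented chain complex of the poset of trees strictly between $T_0$ and $T$. If $T$ has at least two carets, this poset has a least element, the root caret, and the summand is acyclic.

What remains is the subcomplex $\Z\to\Z$ spanned by the caret in degree $1$ and the trivial tree in degree $0$. Its differential is $\partial_0-\partial_1=d-1$. A simply connected complex with this homology is the stated Moore space.
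\end{proof}

Let $\Gamma_c(M)$ be the space of compactly supported sections of the bundle over $M$ with fibres $(\Fr_x)_+\wedge Z$. To a point of $X_p(M)$ we associate a section with values in $(\Fr_x)_+\wedge Z_p$. At a point $x=e(z)$ of a disc $e\in c_0$ with label $\mathbf T\in\T_p$, its value is
\[ [de_z]\wedge z\wedge\mathbf T,\]
where $de_z$ is the differential of $e$, viewed as a frame. Outside the discs its value is the base point. The differential of $e\phi_v$ at $z$ is a positive multiple of that of $e$ at $\phi_v(z)$. Hence this construction commutes with $\partial_0$, and it clearly commutes with the other simplicial operators. We obtain the {\em scanning map}
\[ s:X(M)\longrightarrow\Gamma_c(M).\]
It is strictly natural for orientation-preserving open embeddings, which act on sections through extension by the base point. For straight discs we drop the frame, and get a map $X^+_{\rm st}(\R^2)\to\Omega^2Z$.

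\subsection{Scanning in the plane}

\begin{proposition}\label{plane}
The scanning maps $X^+(\R^2)\to\Gamma_c(\R^2)$ and $X^+_{\rm st}(\R^2)\to\Omega^2Z$ are acyclic.
\end{proposition}

\noindent We treat the two cases together. Let $L=\Fr_0\simeq{\rm SO}(2)$ in the first case, and let $L$ be a point in the second. Put $W_p=L_+\wedge Z_p$ and $W=L_+\wedge Z$.

Let $\N_p$ be the space of pairs $(a,\xi)$, where $a>0$ and $\xi$ is a chain of $p+1$ nonempty configurations in $(0,a)\times(0,1)$. In the second case the discs are required to be straight. Juxtaposition of rectangles makes $\N_p$ and $\N=|\N_\bullet|$ topological semigroups. The semigroup $\N$ is homotopy commutative, because two rectangles can be shrunk and moved around each other. Moreover $\pi_0\N=\Z/(d-1)$ is a group. Fix $\epsilon\in\N$ in its neutral component.

Let $G$ be the monoid of Moore loops in $\Omega W$. Scanning is a homomorphism $s:\N\to G$, and it is weakly equivalent to the map in the proposition.

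\begin{lemma}\label{completion}
Let $\N_\infty$ and $G_\infty\simeq G$ be the mapping telescopes of right multiplication by $\epsilon$ and by $s(\epsilon)$. Then $\N_\infty\to G_\infty$ is acyclic. The same holds for left multiplication.
\end{lemma}

\begin{proof}
Let $\widehat\N_p$ and $\widehat\N$ be the monoids obtained by adjoining a unit. Shrinking discs shows that $\widehat\N_p$ is equivalent to the monoid of configurations of points in the plane with labels in $L\times\T_p$. Under this equivalence, scanning is the usual map to the double loop space of $W_p=S^2\wedge(L\times\T_p)_+$, up to a homeomorphism of $W_p$ which rotates $S^2$ by the frame. The latter map is a group completion \cite{Se,CLM}. Thus $B\widehat\N_p\to\Omega W_p$ is a weak equivalence.

Since all $W_p$ are connected, $|\Omega W_\bullet|\simeq\Omega W$ \cite[Theorem 12.3]{Ma}. Realizing in $p$, we find that $B\widehat\N\to BG\simeq\Omega W$ is a weak equivalence.

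The monoid $\widehat\N$ is homotopy commutative, and each of its components divides that of $\epsilon$. Under these hypotheses, the group completion theorem \cite{McS}, in the form of \cite{RW}, says that the comparison map from the telescope of $\epsilon$ to $\Omega B\widehat\N$ is acyclic. This map is natural in the monoid, and is an equivalence for $G$. Finally, $\N$ and $\widehat\N$ have equivalent telescopes. For left multiplication, pass to the opposite monoids.
\end{proof}

Consider the semi-simplicial space $A_\ell=\N^{\ell+2}$, $\ell\geq0$, whose $\ell+1$ faces multiply adjacent factors. The total product is an augmentation to $\N$.

\begin{lemma}\label{split}
The augmentation $\|A_\bullet\|\to\N$ is a weak equivalence.
\end{lemma}

\begin{proof}
We have $A_\ell=|A_{\ell,\bullet}|$ with $A_{\ell,p}=\N_p^{\ell+2}$. Define the {\em weight} of a point of $\N_p$ to be the number of discs of $c_0$, and the weight of a tuple to be the sum of the weights of its entries. The simplicial operators in the $p$-direction do not decrease weight, and the faces in the $\ell$-direction preserve it. So the points of weight at least $n$ define subspaces $\N^{\geq n}\subset\N$ and $A_\ell^{\geq n}\subset A_\ell$.

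These inclusions are homotopy equivalences. To see this, let $\sigma$ replace every disc $e$ by $e\phi_1,\dots,e\phi_d$. It is a continuous order-preserving map of the poset of configurations, or of tuples of configurations, and $c\leq\sigma c$. Hence it is homotopic to the identity, both on the whole space and on the part of weight at least $n$. It multiplies weights by $d$. A large power of $\sigma$ is therefore a homotopy inverse to the inclusion.

It is thus enough to prove that $\|A_\bullet^{\geq n}\|\to\N^{\geq n}$ is $(n-2)$-connected for every $n$. Realization preserves connectivity, so we may fix $p$. Both sides then split according to the weight, and we may fix the weight $m\geq n$.

Let $Y\subset\N_p$ be the part of weight $m$. Let $x_1\leq\dots\leq x_m$ be the abscissae of the centres $e(0)$ of the discs of $c_0$. For $1\leq j<m$, let $Y_j\subset Y$ be the open set where $x_j<x_{j+1}$. Replacing discs by their centres, frames and labels does not change the weak homotopy type of $Y$, or of any union or intersection of the $Y_j$. After this replacement, $Y$ is a bundle with fibre $(L\times\T_p)^m$ over the manifold of pairs consisting of a rectangle and $m$ unordered points in it.

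The weight $m$ part of $A_{\ell,p}$ is a disjoint union indexed by the sequences $0<j_0<\dots<j_\ell<m$, where $j_i$ is the total weight of the first $i+1$ factors. Multiplication maps the corresponding summand to $Y_{j_0}\cap\dots\cap Y_{j_\ell}$. This is a weak equivalence: on the level of centres, it forgets a vertical wall chosen in each of the $\ell+1$ gaps, which is a contractible choice. The $i$-th face omits $j_i$. By the nerve theorem for open covers, the weight $m$ part of $\|A_{\bullet,p}\|$ maps by a weak equivalence to $\bigcup_jY_j$.

The complement of this union is the locus where all centres lie on one vertical line. In the manifold of centres this is a closed submanifold of codimension $m-1$. By general position, $\bigcup_jY_j\to Y$ is $(m-2)$-connected.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
For a local system $\Lambda$ on $G$, write $H_*(G,\N;\Lambda)$ for the relative homology of $s$. We must show that it vanishes. The semigroup $\N$ acts on the pair $(G,\N)$ by left multiplications $\lambda_u$, $u\in\N$.

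\vspace{0.2cm}\noindent
{\em Step 1: each map $(\lambda_u)_*:H_*(G,\N;\lambda_u^*\Lambda)\to H_*(G,\N;\Lambda)$ is zero.}

The map $\lambda_u$ is a homotopy equivalence of $G$. So any local system $\Lambda'$ can be identified with $\lambda_u^*\Lambda$ for some $\Lambda$, which is unique up to unique isomorphism. The kernel of $(\lambda_u)_*$ is therefore a well-defined subgroup
\[ \mathcal K_u\subset H_*(G,\N;\Lambda'),\]
and it depends only on the component of $u$. Clearly $\mathcal K_u\subset\mathcal K_{u'u}$. As $\pi_0\N$ is a group, all the $\mathcal K_u$ coincide. By Lemma \ref{completion} for left multiplication, each class is killed by some power of $\epsilon$. Hence $\mathcal K_u$ is the whole group.

\vspace{0.2cm}\noindent
{\em Step 2: the action map $\|\N^{\bullet+1}\times(G,\N)\|\to(G,\N)$ is an isomorphism in homology with coefficients in any $\Lambda$.}

For the second member of the pair, this is Lemma \ref{split}. Right multiplication by $\epsilon$ on the last factor commutes with the faces and with the augmentation. So Lemma \ref{split} also shows that $\|\N^{\bullet+1}\times\N_\infty\|\to\N_\infty$ is a weak equivalence. The maps $\N_\infty\to G_\infty\leftarrow G$ are equivariant for the left action. The first is acyclic by Lemma \ref{completion}, and the second is an equivalence. This gives the assertion for $G$.

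\vspace{0.2cm}\noindent
{\em Step 3: conclusion.}

Suppose that $H_n(G,\N;\Lambda)\neq0$ for some $\Lambda$, and take $n$ minimal among all local systems. Step 2 gives a spectral sequence
\[ E^1_{\ell,i}=H_i\big(\N^{\ell+1}\times(G,\N);\Lambda\big)\Longrightarrow H_{\ell+i}(G,\N;\Lambda),\]
where $\Lambda$ is pulled back along the action. Apply the Serre spectral sequence to the projection onto $\N^{\ell+1}$. By minimality of $n$, we get $E^1_{\ell,i}=0$ for $i<n$, and $E^1_{0,n}$ is generated by the images of the groups
\[ H_n\big(\{u\}\times(G,\N);\lambda_u^*\Lambda\big),\qquad u\in\N.\]
Thus $H_n(G,\N;\Lambda)$ is generated by the images of the maps $(\lambda_u)_*$. These vanish by Step 1, a contradiction.
\end{proof}

\begin{remark}
For $X^+(\R^2)$, the stability theorem of \cite{SkW} could replace Lemma \ref{split} and the three steps above. It does not cover straight discs.
\end{remark}

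\section{The proofs of theorems \ref{finite} and \ref{braided}}

\subsection{From the plane to a surface}

Let $M$ be the interior of $O$. Let $\U$ be the poset of open subsets of $M$ which are finite disjoint unions of open discs, the empty set included. Let $\U^s$ have as objects the nonempty members of $\U$, and as morphisms the inclusions which are surjective on $\pi_0$. We use three results in the form given by Lurie \cite{Lu}.

\begin{enumerate}
\item[(d)] Let $\chi$ be a functor from a small category to the open subsets of a space $Y$. Suppose that, for each $y\in Y$, the full subcategory of objects $i$ with $y\in\chi(i)$ is weakly contractible. Then $\hocolim\chi\to Y$ is a weak equivalence \cite[Theorem A.3.1]{Lu}.
\item[(e)] For a connected manifold $M$ and a finite, possibly empty, subset $S\subset M$, the space $R_S(M)$ of nonempty finite subsets of $M$ containing $S$ is weakly contractible \cite[\S5.5.1]{Lu}. This is the contractibility of the Ran space.
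\item[(f)] For a bundle of pointed simply connected spaces over the surface $M$, the map $\hocolim_{U\in\U}\Gamma_c(U)\to\Gamma_c(M)$ is a weak equivalence \cite[Theorem 5.5.6.6]{Lu}. This is the nonabelian Poincar\'e duality of Salvatore, Segal and Lurie; see also \cite{AyF}.
\end{enumerate}

\noindent We need the version of (f) without units. It is part of the comparison between chiral homology and the Ran space in \cite[\S5.5.4]{Lu}, and we include the argument.

\begin{lemma}\label{nonunital}
The map $\hocolim_{U\in\U^s}\Gamma_c(U)\to\Gamma_c(M)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $S\subset M$ be finite, and let $\U_S\subset\U$ and $\U_S^s\subset\U^s$ be the full subposets of those $U$ which contain $S$. The poset $\U_S$ is cofiltered, hence weakly contractible.

We claim that $\U^s_S$ is weakly contractible too. For $U\in\U_S^s$ with components $U_i$, let $\chi(U)\subset R_S(M)$ consist of the subsets of $U$ which meet every $U_i$. This is an open set, and it is functorial in $U\in\U^s_S$. It is homeomorphic to $\prod_iR_{S\cap U_i}(U_i)$, so it is weakly contractible by (e). For $S'\in R_S(M)$, the poset of those $U$ with $S'\in\chi(U)$ is cofiltered, as one sees by taking small discs around the points of $S'$. By (d) and (e), we get $|\U^s_S|\simeq R_S(M)\simeq *$.

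Now let $\mathcal D$ be the $\infty$-category of finite disjoint unions of oriented open discs and orientation-preserving embeddings. We show that, for every functor $\mathcal X$ from $\mathcal D$ to spaces,
\[ \hocolim_{\U^s}\mathcal X\longrightarrow\hocolim_{\U}\mathcal X\]
is an equivalence. Both sides commute with homotopy colimits in $\mathcal X$. So we may take $\mathcal X=\Emb(\{1,\dots,n\}\times\R^2,-)$ with $n\geq0$. This functor is naturally equivalent to the space of $n$ distinct ordered framed points. Its values on the sets $U$ are then open subsets of its value on $M$. By (d) and the contractibility of $\U_S$ and $\U_S^s$, both homotopy colimits map by weak equivalences to that value.

Taking $\mathcal X=\Gamma_c$ and applying (f) proves the lemma.
\end{proof}

\begin{proposition}\label{global}
The scanning map $X^+(M)\to\Gamma_c(M)$ is acyclic.
\end{proposition}

\begin{proof}
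For $U\in\U^s$ with components $U_i$, let
\[ X^s(U)=\prod_iX^+(U_i)\subset X^+(M)\]
be the part formed by the configurations in $U$ which meet every $U_i$. It is functorial on $\U^s$, and in each simplicial degree it is an open subspace. For a given nonempty configuration $c_0$, the poset of those $U$ for which $c_0\in X_0^s(U)$ is cofiltered, as one sees by taking small neighbourhoods of the discs of $c_0$. Applying (d) in each simplicial degree gives $\hocolim_{\U^s}X^s(U)\simeq X^+(M)$.

By Lemma \ref{nonunital} and the naturality of scanning, $s$ is thus the homotopy colimit over $\U^s$ of the maps
\[ \prod_iX^+(U_i)\longrightarrow\prod_i\Gamma_c(U_i).\]
These are finite products of acyclic maps by Proposition \ref{plane}, so they are acyclic. A homotopy colimit of acyclic maps is acyclic, by the Bousfield--Kan spectral sequence with local coefficients pulled back from the target.
\end{proof}

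\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{moore}, $\Gamma_c(M)$ is $\Diff(O)$-equivariantly equivalent to $\Gamma(O)$. By Proposition \ref{global}, its set of components is $\pi_0X^+(M)=\Z/(d-1)$. The scanning map is $\Diff(O)$-equivariant, and the induced map of homotopy quotients has the same homotopy fibres. It is therefore acyclic. Restrict it to the component indexed by $r$, and apply Lemma \ref{model}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{binary}]
The space $(\Fr_x)_+\wedge Z_d$ is simply connected, and its reduced homology groups are finite and killed by $d-1$. By Serre's theory of classes, its homotopy groups are finite, of orders invertible in $\Z[\frac1{d-1}]$. Induction over the cells of $O$ gives the same property for the homotopy groups of $\Gamma_r(O)$. Hence $\Gamma_r(O)$ has the $\Z[\frac1{d-1}]$-homology of a point, and for $d=2$ it is weakly contractible. The first assertion now follows from Theorem \ref{finite} and the fibration
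\[\Gamma_r(O)\to\Gamma_r(O)\hq\Diff(O)\to B\Diff(O).\]
For (1), use $\Diff(S^2)\simeq{\rm SO}(3)$. For (2), the space $B\Diff(\Sigma_g)$ is a classifying space of the mapping class group. The acyclic homotopy fibre of $B\B_g\to B\Diff(\Sigma_g)$ is then a classifying space of the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{braided}]
The first map is given by Lemma \ref{model}, Proposition \ref{plane} and Lemma \ref{moore}. The second is the case $O=D$ of Theorem \ref{finite}, since $\Diff(D)$ is contractible and the frame bundle of $D$ is trivial. In both cases we use that all components of a loop space are equivalent. For $d=2$ the Moore space is contractible, and so are both targets.
\end{proof}

\end{document}
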